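\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\def\w{\wedge}
\def\la{\langle}
\def\ra{\rangle}
\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\P{{\mathbf P}}
\def\G{{\mathcal G}}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Monge-Amp\`ere currents and the pseudoeffective cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $2\le p\le n-2$ we construct an abelian variety of dimension $n$ and
K\"ahler forms $\omega_j$ such that the class of
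$\omega_1^p+\cdots+\omega_N^p$ is algebraic but not pseudoeffective. Thus
Demailly's Hodge conjecture for positive currents fails already at the level
of cohomology classes.

By following the Monge-Amp\`ere mass through a degeneration we determine the
effective cones of $E^m\times Y$, where $Y$ is any projective manifold and $E$
is a very general elliptic curve, in terms of those of $Y$. This gives an
algebraic class that is not pseudoeffective, although it and all its
conjugates under automorphisms of $\C$ contain strictly strongly positive
forms. We also show that Demailly's conjecture fails for currents of
bidimension $(1,1)$ on some modification of every projective manifold of
dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$. Integration over a
subvariety $Z$ of codimension $p$ defines a closed strongly positive
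$(p,p)$-current $[Z]$. Pluripotential theory supplies many more such currents,
beginning with the Bedford-Taylor products $(dd^c\varphi+\omega)^p$, where
$\omega$ is a K\"ahler form and $\varphi$ is a bounded $\omega$-psh function.

Andersson-Witt Nystr\"om-Wulcan, \cite{AWW}, extended these products to the
class $\G(X,\omega)$ of functions with finite non-pluripolar energy. Their
Monge-Amp\`ere current splits as
\begin{equation}\label{split}
[dd^c\varphi+\omega]^p=\la dd^c\varphi+\omega\ra^p+S_p^\omega(\varphi),
\end{equation}
where the first term is the non-pluripolar product and the second term records
the mass lost to the singularities. The construction comes from non-proper
intersection theory, \cite{AW, AESWY}, where such currents stand in for
effective cycles: when $\varphi$ has analytic singularities their Lelong
numbers are Segre numbers, and the mass formula in \cite{AWW} plays the role
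of B\'ezout's theorem. The definition, however, allows transcendental data,
and then positivity is all that visibly remains of effectivity. We study how
much this remainder is worth.

\begin{df}
Let $N^p(X)\subset H^{2p}(X,\R)$ be the real span of the classes of
subvarieties of codimension $p$. The \emph{pseudoeffective cone} $\Psef^p(X)$
is the closed convex cone generated by these classes. We let $\Pos^p(X)$ be
the set of classes in $N^p(X)$ that contain a closed strongly positive
$(p,p)$-current.
\end{df}

We have $\Psef^p(X)\subset\Pos^p(X)$. The smaller cone is the one generated by
the currents in \eqref{split} when the class of $\omega$ is rational and
$\varphi$ has analytic singularities, see Proposition~\ref{segre}. The cones
agree for $p=1$ by Demailly, \cite{Dem82}, and for $p=n-1$ by Kleiman's
duality, \cite{Kl}. In the remaining degrees equality would be a theorem of
Kodaira type, producing subvarieties from positive forms.

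Equality would follow from a conjecture in \cite{Dem82}, the \emph{Hodge
conjecture for positive currents}. It states that a closed strongly positive
current whose class lies in the real span of the Hodge classes is a weak limit
of effective cycles with real coefficients. Babaee-Huh, \cite{BH}, found a
counterexample of bidegree $(2,2)$ on a toric fourfold, and
Adiprasito-Babaee, \cite{AB}, extended it to $2\le p\le n-2$. Their arguments
use that a particular current is extremal, and do not exclude effective cycles
in its class. In the positive direction, Debarre-Ein-Lazarsfeld-Voisin,
\cite{DELV}, proved that $\Psef^p=\Pos^p$ for all $p$ on powers of an elliptic
curve with complex multiplication, and on the square of a very general
principally polarized abelian surface. We know of no earlier example where the
two cones differ.

\smallskip

Our first main result is that they can differ in every intermediate degree,
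even for sums of smooth Monge-Amp\`ere forms.

\begin{thm}\label{main}
Assume that $2\le p\le n-2$. There are an abelian variety $X$ of dimension $n$
and translation invariant K\"ahler forms $\omega_1,\ldots,\omega_N$ on $X$
such that the class of
\[
\Theta=\omega_1^p+\cdots+\omega_N^p
\]
is an integer combination of intersections of divisors, but is not
pseudoeffective.
\end{thm}

Hence $\Psef^p=\Pos^p$ holds on all projective manifolds of dimension $n$ if
and only if $p\in\{0,1,n-1,n\}$. The class of $\Theta$ is algebraic, so the
usual Hodge conjecture is not affected. As in \cite{BH} the obstruction comes
from the Hodge index theorem. We apply it to classes that vanish on all
curves. It then becomes a linear inequality, which survives sums and limits of
cycles.

In this example an automorphism of the field $\C$ destroys the positivity of
the class, whereas it preserves effectivity, see Remark~\ref{galois}. One may
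therefore try to repair the conjecture by requiring positivity of all
conjugates. To test this we need to know some effective cones completely, and
this is our second main result.

\begin{thm}\label{product}
Let $Y$ be a projective manifold, and let $E$ be a very general elliptic
curve, i.e., assume that $j(E)$ lies outside a certain countable set depending
on $Y$. Then, for all $m$, every subvariety of $E^m\times Y$ is cohomologous
to a finite sum
\[
\sum_k c_k\, B_k\times V_k,
\]
where $c_k$ are positive rational numbers, $B_k$ are abelian subvarieties of
$E^m$, and $V_k$ are subvarieties of $Y$.
\end{thm}

In particular all the cones $\Psef^p(E^m)$ are generated by abelian
subvarieties, which is the counterpart for a very general curve of the result
in \cite{DELV}. The statement resembles the description of effective cycles on
varieties with a torus action, \cite{FMSS}. For the proof we let $E$
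degenerate and compute where the mixed Monge-Amp\`ere masses of a subvariety
end up. This is an archimedean relative of Gubler's computation of canonical
measures, \cite{Gu1, Gu2}, and of the work of Boucksom-Jonsson, \cite{BJ}, on
limits of volume forms. The idea of constraining cycles on abelian varieties
by a maximal degeneration also occurs in Kontsevich's approach to the Hodge
conjecture, see \cite{Zh}.

It follows from Theorem~\ref{product} that the repaired conjecture is false as
well.

\begin{thm}\label{six}
For any elliptic curves $E_1,E_2$ there is a class
$\gamma\in N^2(E_1^3\times E_2^3)$, given by a fixed rational polynomial in
the divisors $\{z_j=0\}$, $\{z_j+z_l=0\}$ of the two factors, with the
following properties.
\begin{enumerate}
\item For all $E_1,E_2$, the class $\gamma$ contains a strictly strongly
positive smooth form. In particular so does every conjugate of $\gamma$ under
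an automorphism of $\C$.
\item If $E_2$ is arbitrary and $E_1$ is very general, then $\gamma$ is not
pseudoeffective.
\end{enumerate}
\end{thm}

\smallskip

Finally we leave abelian varieties. We also treat bidimension $(1,1)$, which
is not covered by \cite{BH, AB} and where the two cones agree.

\begin{thm}\label{birational}
Let $X$ be any projective manifold of dimension $n$.
\begin{enumerate}
\item If $3\le p\le n-2$, there is a smooth projective modification $X'\to X$
such that $\Psef^p(X')\ne\Pos^p(X')$.
\item If $n\ge3$, there are a smooth projective modification $X'\to X$ and a
closed positive current of bidimension $(1,1)$ on $X'$ that is cohomologous to
an algebraic cycle, but is not a weak limit of effective real cycles.
\end{enumerate}
\end{thm}

Thus Demailly's conjecture holds in bidegree $(p,p)$ on all projective
manifolds of dimension $n$ only in his own case $p=1$ and in the trivial cases
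$p=0,n$.

\smallskip

Section~\ref{back} contains background on positive forms and Monge-Amp\`ere
currents. Theorem~\ref{main} is proved in Section~\ref{ineq}. In
Section~\ref{loss} we compute the loss of mass in a semistable family, and in
Section~\ref{prod} we deduce Theorems~\ref{product} and~\ref{six}.
Theorem~\ref{birational} is proved in Section~\ref{mod}.

\section{Positive forms and Monge-Amp\`ere currents}\label{back}

We refer to \cite{HK} and \cite[Chapter III]{D} for the following notions. For
a $(p,0)$-form $\xi$ we write
\[
Q(\xi)=i^{p^2}\xi\w\bar\xi,
\]
so that $Q(\xi\w\eta)=Q(\xi)\w Q(\eta)$. A $(p,p)$-form is \emph{strongly
positive} if at each point it is a sum of forms $Q(\xi_1\w\cdots\w\xi_p)$,
where $\xi_j$ are $(1,0)$-forms. It is \emph{strictly} strongly positive if it
lies in the interior of this cone; an example is $\omega^p$, where $\omega$ is
K\"ahler. A form is \emph{weakly positive} if its product with every strongly
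positive form of complementary degree is nonnegative; every $Q(\xi)$ is weakly
positive. A current is strongly positive if it is nonnegative on weakly
positive test forms. This property is preserved by proper direct images. We
write $\{T\}$ for the class of a closed current $T$.

\begin{lma}\label{mean}
If $\xi_1,\xi_2,\eta_1,\eta_2$ are $(1,0)$-forms, then
\[
Q(\xi_1\w\xi_2)+Q(\xi_1\w\eta_1+\xi_2\w\eta_2)+Q(\eta_1\w\eta_2)
\]
is strongly positive.
\end{lma}

\begin{proof}
Apply $Q$ to
\[
(\xi_1+\lambda\eta_2)\w(\xi_2-\lambda\eta_1)=
\xi_1\w\xi_2-\lambda(\xi_1\w\eta_1+\xi_2\w\eta_2)+\lambda^2\eta_1\w\eta_2
\]
and take the mean over the three solutions of $\lambda^3=1$.
\end{proof}

\subsection{Analytic singularities}
An $\omega$-psh function has \emph{analytic singularities} if, for some $c>0$
and some coherent ideal sheaf, it is locally of the form $c\log|f|^2+b$, where
the tuple $f$ generates the ideal and $b$ is bounded. The next statement is
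essentially contained in \cite{AW, AESWY}. It is not needed in the proofs, but
it translates our results into statements about the currents \eqref{split}.

\begin{prop}\label{segre}
Let $\omega$ range over the K\"ahler forms on $X$ with rational class, and
$\varphi$ over the $\omega$-psh functions with analytic singularities. Then
the three currents in \eqref{split} have pseudoeffective classes, and the
classes $\{S_p^\omega(\varphi)\}$ generate $\Psef^p(X)$ as a closed convex
cone.
\end{prop}

\begin{proof}
If $\pi$ is a principalization of the ideal, then
$\pi^*(dd^c\varphi+\omega)=c[D]+\theta$, where $D$ is an effective divisor and
$\theta$ is a closed positive current with bounded potentials. Thus
$\{\theta\}$ is a nef real divisor class. We have, cf.\
\cite[Example~4.1]{AWW},
\[
\la dd^c\varphi+\omega\ra^p=\pi_*\theta^p,\qquad
S_p^\omega(\varphi)=c\,\pi_*([D]\w\theta^{p-1}),
\]
and both classes are pseudoeffective. Conversely, let $Z$ be irreducible of
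codimension $p$. Choose sections $f$ of a positive Hermitian line bundle, with
Chern form $\omega$, that generate the ideal of $Z$. King's formula gives
$S_p^\omega(\log|f|^2)=[Z]$.
\end{proof}

\subsection{Powers of elliptic curves}\label{ell}
On an elliptic curve $E$ we always use a flat coordinate $z$ such that
$\int_EQ(dz)=1$. We identify classes on abelian varieties with their
translation invariant representatives. On $E_1^m\times E_2^m$, with
coordinates $z_j$ and $w_k$, we let
\[
a_{jl}=i\,dz_j\w d\bar z_l,\qquad b_{kh}=i\,dw_k\w d\bar w_h.
\]
For a real matrix $M$ we let $\psi_M=\sum M_{jk}\,dz_j\w dw_k$. Then
\begin{equation}\label{expand}
Q(\psi_M)=\sum M_{jk}M_{lh}\,a_{jl}\w b_{kh}.
\end{equation}

Given $0\neq v\in\operatorname{End}(E)^m$, let $D_v$ be the pullback of the
origin under the homomorphism $z\mapsto v\cdot z$ from $E^m$ to $E$. Its class
is $Q(v\cdot dz)$. The classes of the $D_v$ with $v\in\Z^m$ therefore span the
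real space of all $\sum H_{jl}a_{jl}$ with $H$ real and symmetric. If $E$ has
complex multiplication and all $v$ are allowed, we obtain all Hermitian $H$.

\section{A mass inequality for algebraic cycles}\label{ineq}

\begin{lma}\label{index}
Let $\tau$ be a smooth closed $(1,1)$-form, not necessarily real, on a
projective manifold $X$. Assume that $\int_C\tau=0$ for every curve
$C\subset X$. Then
\[
\int_Z\tau\w\bar\tau\le0
\]
for every surface $Z\subset X$.
\end{lma}

\begin{proof}
Write $\tau=\tau_1+i\tau_2$ with real closed $(1,1)$-forms $\tau_j$, so that
$\tau\w\bar\tau=\tau_1^2+\tau_2^2$. On a projective resolution of a component
of $Z$ the pullback of $\tau_j$ has integral zero over an ample curve. Hence
$\int_Z\tau_j^2\le0$ by the Hodge index theorem.
\end{proof}

If $\tau$ is real and $\omega$ is a K\"ahler form with rational class, the
lemma says that the Monge-Amp\`ere mass $\int_Z(\omega+\tau)^2$ is at most
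$\int_Z\omega^2$. We will see that $Z$ cannot be replaced by a strongly
positive form with algebraic class.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $E_1$ and $E_2$ be non-isogenous elliptic curves with complex
multiplication, and let $X=E_1^2\times E_2^2\times E_1^{n-4}$, with
coordinates $z,w,u$. The N\'eron-Severi group of $E_1\times E_2$ is generated
by the two factors, so $dz\w d\bar w$ has integral zero over each curve there.
By projecting to $E_1\times E_2$ we see that
\[
\tau=dz_1\w d\bar w_1+dz_2\w d\bar w_2
\]
has integral zero over each curve in $X$. By Lemma~\ref{index},
\[
\Psi_0:=-\tau\w\bar\tau=a_{11}\w b_{11}+a_{22}\w b_{22}
+a_{12}\w b_{21}+a_{21}\w b_{12}
\]
has nonnegative integral over each surface in $X$.

On the other hand, by Lemma~\ref{mean},
\begin{align*}
\Theta_0&:=Q(dz_1\w dz_2)+Q(dw_1\w dw_2)+Q(dz_1\w dw_2-dz_2\w dw_1)\\
&=a_{11}\w a_{22}+b_{11}\w b_{22}+a_{11}\w b_{22}+a_{22}\w b_{11}
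-a_{12}\w b_{21}-a_{21}\w b_{12}
\end{align*}
is strongly positive. The only nonzero products of two of the forms $a_{jl}$
are $a_{11}\w a_{22}$ and $a_{12}\w a_{21}=-a_{11}\w a_{22}$, and likewise for
the $b_{kh}$. It follows that
\begin{equation}\label{minus}
\Theta_0\w\Psi_0=-2\,a_{11}\w a_{22}\w b_{11}\w b_{22}.
\end{equation}

Now let
\[
\Theta_1=\Theta_0\w Q(du_1\w\cdots\w du_{p-2}),\qquad
\Psi=\Psi_0\w Q(du_{p-1}\w\cdots\w du_{n-4}),
\]
where empty products are $1$. By \eqref{minus}, $\int_X\Theta_1\w\Psi=-2$. If
$Z\subset X$ has codimension $p$, then $\int_Z\Psi$ is the mean of the
integrals of $\Psi_0$ over the fibers of $(u_{p-1},\ldots,u_{n-4})|_Z$, and
the generic fiber is a surface or empty. Hence
\begin{equation}\label{nef}
\int_Z\Psi\ge0\quad\text{for every subvariety $Z$ of codimension $p$.}
\end{equation}

Since both curves have complex multiplication, $\Theta_1$ and $\Psi$ are real
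polynomials in divisor classes, see Section~\ref{ell}. Let $U$ be the real
span of the products of $p$ divisor classes. The set of strictly strongly
positive $\Theta\in U$ such that $\int_X\Theta\w\Psi<0$ is an open cone in
$U$. It is nonempty, since it contains $\Theta_1+\epsilon\omega^p$ if $\omega$
is ample and $\epsilon>0$ is small. Thus it contains an integer combination
$\Theta$ of products of divisor classes. By \eqref{nef}, this class is not
pseudoeffective.

Finally, the convex cone of finite sums of $p$th powers of invariant K\"ahler
forms is dense in the cone of invariant strongly positive forms, since
$(\sum_1^pQ(\xi_j)+\epsilon\omega)^p$ tends to $p!\,Q(\xi_1\w\cdots\w\xi_p)$.
A convex set in finite dimension contains the interior of its closure, so
$\Theta$ is such a sum.
\end{proof}

\begin{remark}\label{galois}
Take $n=4$, $E_1=\{y^2=x^3-x\}$, and $E_2=\{y^2=x^3-1\}$. Let $\sigma$ be an
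automorphism of $\C$ that fixes $i$ and conjugates $e^{2\pi i/3}$;
automorphisms of this kind were used by Charles, \cite{Ch}. Since $X$ is
defined over $\Q$, $\sigma$ permutes its subvarieties and preserves
intersection numbers. It fixes the divisors $D_v$ on $E_1^2$ and maps $D_v$ to
$D_{\bar v}$ on $E_2^2$. On polynomials in divisor classes it thus acts by
$b_{kh}\mapsto b_{hk}$. This is the partial transposition in Peres' test for
entanglement, \cite{P}. It maps $\Psi_0$ to the weakly positive form
$Q(dz_1\w dw_1+dz_2\w dw_2)$. By \eqref{minus} the conjugate of
$\{\Theta_0\}$ contains no strongly positive current. Hence $\Pos^2(X)$,
unlike $\Psef^2(X)$, is not invariant under $\sigma$.
\end{remark}

\section{Loss of mass in semistable families}\label{loss}

Let $\mathcal U$ be the unit polydisc in $\C^{d+1}$ with coordinates
$t_0,\ldots,t_d$. Fix $q\le d$, let $s=t_0\cdots t_q$, and denote the fibers
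of $s$ by $Z_s$. Throughout this section $L=\log(1/|s|)$. For
$I\subset\{0,\ldots,q\}$ we let
\[
\delta_I=\bigwedge_{\nu\in I}\frac{dt_\nu}{t_\nu},\qquad
S_I=\{t_\nu=0,\ \nu\in I\}.
\]
A \emph{logarithmic $r$-form} is a sum $\alpha=\sum_{|I|\le r}\delta_I\w\beta_I$,
where $\beta_I$ is a holomorphic $(r-|I|)$-form. If $|K|=r+1$, we let
$\alpha_K$ be the residue of $(ds/s)\w\alpha$ along $S_K$. It is the
restriction to $S_K$ of the coefficient of $\delta_K$ with respect to the
frame $dt_0/t_0,\ldots,dt_q/t_q,dt_{q+1},\ldots,dt_d$.

The next result says that the normalized mass of $Q(\alpha)$ escapes to the
strata of codimension $r$ in the central fiber. For $r=d$ it is a special case
of the asymptotics in \cite{BJ}.

\begin{prop}\label{limit}
If $\alpha$ is a logarithmic $r$-form, $0\le r\le d$, then
\begin{equation}\label{escape}
\frac{1}{(4\pi L)^r}\,Q(\alpha)\w[Z_s]\to
\frac1{r!}\sum_{|K|=r+1}|\alpha_K|^2\,[S_K],\quad s\to0,
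\end{equation}
weakly in $\mathcal U$.
\end{prop}

\begin{proof}
We first show that, with $k=|I|$,
\begin{equation}\label{model}
\frac{1}{(4\pi L)^k}\,Q(\delta_I)\w[Z_s]\to
\frac1{k!}\sum_{\nu\le q,\ \nu\notin I}[S_{I\cup\{\nu\}}].
\end{equation}
If $I=\{0,\ldots,q\}$, then $\delta_I$ is divisible by $ds$ and both sides
vanish. Otherwise, by Fubini's theorem, $Q(\delta_I)\w[Z_s]$ is the integral
of the currents
\begin{equation}\label{slice}
\Big[\,t_I=\zeta,\ \prod_{\nu\le q,\ \nu\notin I}t_\nu=c\,\Big],\qquad
c=s\Big/\prod_{\nu\in I}\zeta_\nu,
\end{equation}
with respect to the measure $\bigwedge Q(d\zeta_\nu/\zeta_\nu)$ on the set
where $|\zeta_\nu|<1$ and $|c|<1$. In the variables $-\log|\zeta_\nu|$ this
set is a simplex of side $L$, and its measure is $(4\pi L)^k/k!$. The currents
\eqref{slice} have locally uniformly bounded mass and depend weakly
continuously on $(\zeta,c)$. Outside a subset of relative measure
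$O(L^{-1/2})$, the numbers $|\zeta_\nu|$ and $|c|$ are all at most
$e^{-\sqrt L}$. Since \eqref{slice} equals $\sum_\nu[S_{I\cup\{\nu\}}]$ when
$(\zeta,c)=0$, we get \eqref{model}.

Next, given a strongly positive test form $\chi$ of bidegree $(d-r,d-r)$, let
\[
\|\alpha\|_s^2=\frac1{(4\pi L)^r}\int_{Z_s}Q(\alpha)\w\chi.
\]
This defines a seminorm, since $Q(\alpha)$ is weakly positive. By
\eqref{model}, $\|\delta_I\w\beta_I\|_s\to0$ if $|I|<r$. If $|I|=r$, the limit
of $\|\delta_I\w\beta_I\|_s^2$ is at most a constant times
$\sum_K\int_{S_K}\chi$, where $|K|=r+1$ and the constant is uniform for $\chi$
supported in a fixed compact set. It follows that the currents on the left in
\eqref{escape} have locally bounded mass, and that the trace measure of any
weak limit is locally dominated by a multiple of that of $\sum_K[S_K]$. Such a
limit is therefore carried by the set of points where exactly $r+1$ of
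$t_0,\ldots,t_q$ vanish.

Near such a point of $S_K$ we use the relation $ds/s=0$ on $Z_s$ to eliminate
$dt_\nu/t_\nu$ for one $\nu\in K$. With $I=K\setminus\{\nu\}$ we get
\[
\alpha=f\delta_I+\sum_{J\subsetneq I}\delta_J\w\beta'_J\quad\text{on }Z_s,
\]
where $f$ and $\beta'_J$ are holomorphic near the point and
$f|_{S_K}=\pm\alpha_K$. The seminorm of the last sum tends to $0$, so by
\eqref{model} the limit near this point is $|\alpha_K|^2[S_K]/r!$. This proves
\eqref{escape}.
\end{proof}

\section{Products with a very general elliptic curve}\label{prod}

\begin{proof}[Proof of Theorem~\ref{product}]
Consider the Legendre family $E_\lambda$, $\lambda\neq0,1$. For each $m$ the
relative Hilbert scheme of the family $E_\lambda^m\times Y$ has countably many
irreducible components. We discard the countably many $\lambda$ that are
images of non-dominant components. Let $E$ be one of the remaining curves, and
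let $Z\subset E^m\times Y$ be irreducible of dimension $d$. Then there are a
smooth connected algebraic curve $C$, dominating the $\lambda$-line, and a
flat family of irreducible subvarieties $Z_c\subset E_c^m\times Y$, $c\in C$,
that has $Z$ as a member.

\smallskip

We first locate the class of $Z$. It is invariant under the monodromy over
$C$, which acts through a subgroup of finite index in $\SL_2(\Z)$. Such a
subgroup is Zariski dense in $\SL_2$. Hence
$\{Z\}\in\mathcal R\otimes H^*(Y,\R)$, where $\mathcal R$ is the ring of
$\SL_2$-invariants in $H^*(E^m,\R)=\bigwedge(\R^2\otimes\R^m)$. By the first
fundamental theorem of invariant theory, $\mathcal R$ is generated by its
elements of degree two, and thus by the classes $Q(v\cdot dz)$, $v\in\Z^m$.
Since $\SL_2$ is reductive, the Poincar\'e pairing is nondegenerate on
$\mathcal R\otimes H^*(Y,\R)$. Consequently $\{Z\}$ is determined by the
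numbers
\begin{equation}\label{numbers}
\int_Z\theta\w\chi,\qquad
\theta=Q\big((v_1\cdot dz)\w\cdots\w(v_r\cdot dz)\big),
\end{equation}
where $0\le r\le d$, $v_k\in\Z^m$, and $\chi$ is a closed $(d-r,d-r)$-form on
$Y$. The divisors $D_v$ exist in the whole family, so these numbers do not
change if $Z$ is replaced by $Z_c$.

\smallskip

Next we degenerate. The $j$-invariant has a pole at some point of the
compactification of $C$. After a finite base change the family $E_c$ extends
over this point to a smooth surface $\mathcal E$ with a fiber of Kodaira type
$I_e$, $e\ge1$. The standard description of such a fiber, see
\cite[Chapter V, Sections 9--10]{BHPV}, gives a coordinate $s$ on the base
such that
\[
E_s=\C^*/s^{e\Z},
\]
and such that near each point of the singular fiber there is a branch $x$ of
the coordinate on $\C^*$ for which $x$ and $s^e/x$ are holomorphic. These two
properties persist under a further base change $s\mapsto s^N$, with $e$
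replaced by $Ne$.

We take the closure of the family $Z_s$ in the product of $Y$ and the $m$-fold
fiber product of $\mathcal E$, and apply semistable reduction, \cite{KKMS}.
After such a base change we get a manifold $\mathcal Z$ that is proper over a
disc, whose central fiber is a reduced divisor with simple normal crossings,
and whose other fibers map birationally onto the $Z_s$. It has a holomorphic
map $g$ to $Y$ and $m$ holomorphic maps to $\mathcal E$.

Near a point of the central fiber we choose coordinates as in
Section~\ref{loss}. (This may change $s$ by a constant factor, which does not
affect \eqref{escape}.) There the coordinates of the $m$ factors $E_s$ have
branches $x_1,\ldots,x_m$ that divide $s^e$. Thus
\[
x_j=(\text{unit})\cdot\prod_{\nu\le q}t_\nu^{n_{\nu j}}
\]
for certain vectors $n_\nu\in\Z^m$. Another choice of branches adds the same
vector to all $n_\nu$. Let $S$ be a connected component of an intersection of
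$r+1$ components of the central fiber, locally given by $t_0=\cdots=t_r=0$. It
follows that the vectors $n_\nu-n_0$, $1\le\nu\le r$, only depend on $S$ and
the ordering of these components. Let $\beta_S\colon E^r\to E^m$ be the
homomorphism that has them as columns.

Since $\int_{E_s}Q(dx/x)=4\pi eL$, on the fiber over $s$ we have
\[
\theta=\frac{Q(\alpha)}{(4\pi eL)^r},\qquad
\alpha=\bigwedge_{k=1}^r\ \sum_{j=1}^m v_{kj}\frac{dx_j}{x_j}.
\]
The form $\alpha$ is logarithmic. Up to sign, the residue of $(ds/s)\w\alpha$
along $S$ is the determinant of the $r\times r$ matrix
$\big(v_k\cdot(n_\nu-n_0)\big)$, and the square of this determinant equals
$\int_{E^r}\beta_S^*\theta$. We now let $s\to0$ in \eqref{numbers}. By
Proposition~\ref{limit} and a partition of unity,
\[
\int_Z\theta\w\chi=\frac1{e^r\,r!}\sum_{\dim S=d-r}\
\int_{E^r}\beta_S^*\theta\int_Sg^*\chi.
\]
The cycle $(\beta_S)_*E^r\times g_*S$ has its class in
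$\mathcal R\otimes H^*(Y,\R)$, and it annihilates the forms in
\eqref{numbers} that belong to other values of $r$. We conclude that
\begin{equation}\label{formula}
\{Z\}=\sum_{r=0}^d\frac1{e^r\,r!}\sum_{\dim S=d-r}
\big\{(\beta_S)_*E^r\times g_*S\big\}.
\end{equation}
Each nonzero term in \eqref{formula} is a positive rational multiple of a
product of an abelian subvariety of $E^m$ and a subvariety of $Y$.
\end{proof}

\subsection{A class whose conjugates are all positive}
In the rest of this section indices are taken modulo $3$. We need the
biquadratic form of Choi-Lam, \cite{CL},
\[
F(x,y)=\sum_{j=1}^3\big(x_j^2y_j^2+x_j^2y_{j+1}^2
-2x_jx_{j+1}y_jy_{j+1}\big).
\]

\begin{lma}[\cite{CL}]\label{choi}
We have $F\ge0$ on $\R^3\times\R^3$.
\end{lma}

\begin{proof}
We may assume that all $y_j\ne0$. Let $r_j=y_{j+1}^2/y_j^2$. Since
\[
F=\sum_j(2+r_j)(x_jy_j)^2-\Big(\sum_jx_jy_j\Big)^2,
\]
by the Cauchy-Schwarz inequality it suffices to show that
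$\sum_j1/(2+r_j)\le1$. As $r_1r_2r_3=1$, this is equivalent to
$r_1r_2+r_2r_3+r_3r_1\ge3$, which is the arithmetic-geometric mean inequality.
\end{proof}

The form $\rho$ below is a symmetric variant of the matrices that St\o rmer,
\cite{St}, used to test the positive map associated with $F$.

\begin{proof}[Proof of Theorem~\ref{six}]
On $E_1^3\times E_2^3$ let $\omega'=\sum a_{jj}$, $\omega''=\sum b_{jj}$, and
\begin{multline*}
\rho=\sum_{j=1}^3\Big(a_{jj}\w b_{jj}+\tfrac14a_{jj}\w b_{j+1,j+1}
+4a_{j+1,j+1}\w b_{jj}\\
+(a_{j,j+1}+a_{j+1,j})\w(b_{j,j+1}+b_{j+1,j})\Big).
\end{multline*}
We let $\gamma$ be the class of
\[
\Theta=\rho+A\big((\omega')^2+(\omega'')^2\big)+\tfrac18(\omega'+\omega'')^2,
\]
where $A$ is a large integer. Since $a_{jj}=Q(dz_j)$ and
$a_{jl}+a_{lj}=Q(dz_j+dz_l)-Q(dz_j)-Q(dz_l)$, and likewise for the $b_{kh}$,
it is a rational polynomial of the stated kind.

Let $e_{jk}$ be the elementary $3\times3$ matrices and let
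$N_j=\frac12e_{j,j+1}+2e_{j+1,j}$. By \eqref{expand},
$\rho=Q(\psi_I)+\sum_jQ(\psi_{N_j})$, where $I$ is the identity matrix. For
each of the four $\epsilon\in\{\pm1\}^3$ with
$\epsilon_1\epsilon_2\epsilon_3=-1$, let
$M_\epsilon=I+\frac25\sum_j\epsilon_jN_j$. Then
\[
\det M_\epsilon=1-3\Big(\frac25\Big)^2
-\Big(8+\frac18\Big)\Big(\frac25\Big)^3=0.
\]
The means of $\epsilon_j$ and of $\epsilon_j\epsilon_k$, $j\ne k$, over these
four vectors vanish, and so
\begin{equation}\label{ranktwo}
\rho=\frac14\sum_\epsilon Q(\psi_{M_\epsilon})
+\frac{21}{25}\sum_jQ(\psi_{N_j}).
\end{equation}
Every matrix $M$ in \eqref{ranktwo} has rank at most $2$. Hence
$\psi_M=\xi_1\w\eta_1+\xi_2\w\eta_2$, where the $\xi_k$ are combinations of
the $dz_j$ and the $\eta_k$ of the $dw_j$. For large $A'$ the forms
$A'(\omega')^2-Q(\xi_1\w\xi_2)$ and $A'(\omega'')^2-Q(\eta_1\w\eta_2)$ are
strongly positive. By Lemma~\ref{mean} it follows that
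$\rho+A((\omega')^2+(\omega'')^2)$ is strongly positive for some $A$ that is
independent of the curves. Thus $\Theta$ is strictly strongly positive.

An automorphism $\sigma$ of $\C$ takes $\gamma$ to the class given by the same
polynomial on $(E_1^\sigma)^3\times(E_2^\sigma)^3$. This proves (1).

\smallskip

Given an invariant $(2,2)$-form, let $c(jl;kh)$ be the real part of its
coefficient of $a_{jl}\w b_{kh}$. Consider the linear functional
\[
\Lambda=\sum_{j=1}^3\big(c(jj;jj)+c(jj;j{+}1\,j{+}1)
-2c(j\,j{+}1;j\,j{+}1)\big).
\]
It vanishes on pullbacks from either factor. Moreover $\Lambda(\rho)=-9/4$ and
$\Lambda(\omega'\w\omega'')=6$, so that
\[
\Lambda(\gamma)=-\tfrac94+\tfrac64<0.
\]

Assume that $E_1$ is very general; in particular it does not have complex
multiplication. By Theorem~\ref{product} with $Y=E_2^3$, to prove (2) it is
enough to check that $\Lambda\{B\times V\}\ge0$ whenever $B$ is an abelian
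subvariety of $E_1^3$ and $B\times V$ has codimension $2$. Unless both $B$ and
$V$ are divisors, the class is a pullback from one factor. If they are
divisors, then $\{B\}=Q(x\cdot dz)$ for some $x\in\R^3$, and
$\{V\}=\sum K_{kh}b_{kh}$ for some positive semidefinite Hermitian matrix $K$.
Write $\re K=\sum_\mu y^\mu(y^\mu)^t$ with $y^\mu\in\R^3$. Then
\[
\Lambda\{B\times V\}=\sum_\mu F(x,y^\mu)\ge0
\]
by Lemma~\ref{choi}.
\end{proof}

\begin{remark}
If $E_1$ and $E_2$ are isogenous and have complex multiplication, then
$\Psef^2=\Pos^2$ by \cite{DELV}. In this case $\gamma$ lies in the interior of
$\Psef^2$, and so it has an effective multiple. Thus the class in
Theorem~\ref{six} has an effective multiple for a dense set of pairs
$(E_1,E_2)$.
\end{remark}

\section{Modifications}\label{mod}

The idea of the proof of Theorem~\ref{birational} is to place a current on a
hypersurface whose normal bundle is so negative that approximating cycles are
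forced into the hypersurface. We begin with the simplest case.

\begin{ex}
Let $W\subset\P^3$ be a smooth quartic of Picard number less than $20$, and
let $\kappa$ be a K\"ahler form on $W$ with $\{\kappa\}\notin N^1(W)$. Let
$X'$ be the blowup of $\P^3$ along a smooth curve cut out on $W$ by a quintic,
and let $T$ be the current defined by $\kappa$ on the strict transform
$Y\simeq W$. All of $H^4(X',\R)$ is spanned by classes of curves. If $H$ is
the pullback of a plane, then $Y+H$ is trivial on $Y$. Assume that effective
real cycles $Z_j$ converge to $T$, and let $Z_j''$ be the sum of the
components of $Z_j$ that are not contained in $Y$. Then
\[
H\cdot Z_j''\le(Y+H)\cdot Z_j\to0.
\]
Pushing forward to $\P^3$ we find that $\kappa$ is a limit of cycles in $W$,
which is impossible.
\end{ex}

\begin{lma}\label{trap}
Let $X$ and $W$ be projective manifolds with $\dim W<\dim X=n$ and $n\ge3$.
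Let $W$ be embedded in a product $P$ of projective spaces. Then there are a
sequence of blowups with smooth centers $X'\to X$, a smooth connected
hypersurface $\iota\colon Y\to X'$, and a morphism $G\colon X'\to P$ with
$G(Y)=W$, such that the following holds.

Let $Z_j$ be effective real cycles of dimension $d\ge1$ on $X'$ whose classes
converge to an element of $\iota_*H^*(Y,\R)$. Then $G_*Z_j=W_j+R_j$, where
$W_j$ is an effective real cycle in $W$ and the mass of $R_j$ tends to $0$.
\end{lma}

\begin{proof}
Choose a hypersurface in $\P^n$ that is birational to
$W\times\P^{n-1-\dim W}$, and let $Y_0$ be a component of its preimage under a
finite morphism $X\to\P^n$. Then there is a dominant rational map from $Y_0$
to $W$. In an affine chart of $P$ it is given by rational functions on $Y_0$.
By lifting them to the local ring of $X$ along $Y_0$, we extend it to a
rational map from $X$ to $P$. By Hironaka's theorem there is a sequence of
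blowups $X_1\to X$ after which this map is a morphism and the strict transform
$Y_1$ of $Y_0$ is smooth.

Let $H_1$ be an ample divisor on $X_1$ such that $H_1+Y_1$ is very ample, and
let $X'$ be the blowup of $X_1$ along a smooth divisor in $Y_1$ that belongs
to the restriction of this linear system. Let $G\colon X'\to P$ be the induced
map, $Y\simeq Y_1$ the strict transform, and $H$ the pullback of $H_1$. The
normal bundle of $Y$ is the restriction of $Y_1-(H_1+Y_1)$, so $Y+H$ is
trivial on $Y$.

Write $Z_j=Z_j'+Z_j''$, where $Z_j'$ consists of the components contained in
$Y$. Since $H$ is nef, $Y\cdot H^{d-1}\cdot Z_j''\ge0$. Thus
\[
H^d\cdot Z_j''\le(Y+H)\cdot H^{d-1}\cdot Z_j''
=(Y+H)\cdot H^{d-1}\cdot Z_j\to0.
\]
As $H_1$ is ample, the mass of the image of $Z_j''$ in $X_1$ tends to $0$, and
hence so does the mass of $R_j=G_*Z_j''$. We let $W_j=G_*Z_j'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{birational}]
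To prove (1), let $W$ be the abelian variety of dimension $n-1$ from the proof
of Theorem~\ref{main}, with the forms $\Theta$ of bidegree $(p-1,p-1)$ and
$\Psi$ of bidegree $(n-p,n-p)$. Embed $W$ in $P$ by very ample line bundles
whose classes span $N^1(W)$. Since $\Psi$ is a polynomial in divisor classes,
it is cohomologous to the restriction of a closed form $\tilde\Psi$ on $P$.

Apply Lemma~\ref{trap}, and let $g=G\circ\iota\colon Y\to W$ and
$T=\iota_*g^*\Theta$. Then $\{T\}\in\Pos^p(X')$. If $\{T\}$ were the limit of
the classes of effective real cycles $Z_j$, then by \eqref{nef}
\[
\deg g\int_W\Theta\w\Psi=\int_{X'}T\w G^*\tilde\Psi
=\lim_{j\to\infty}\int_{W_j}\Psi\ge0,
\]
contrary to the choice of $\Theta$.

\smallskip

To prove (2), let $W=E\times E$, where $E$ does not have complex
multiplication. Then $N^1(W)$ is spanned by $a_{11}$, $a_{22}$, and
$a_{12}+a_{21}$. Its orthogonal complement
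$V=\operatorname{Sym}^2H^1(E,\Q)$ in $H^2(W,\Q)$ has $\dim V^{2,0}=1$ and
contains no nonzero rational $(1,1)$-class, so it is a simple Hodge structure.

We claim that $E$ can be chosen so that $V$ is not isomorphic to a summand of
$H^2(X,\Q)$. Indeed, up to isomorphism there are finitely many simple
summands. An isomorphism from $V$ to one of them is given by a rational
matrix, and this matrix determines the line $V^{2,0}$ and hence the period of
$E$. So only countably many $E$ are excluded.

Apply Lemma~\ref{trap} to any projective embedding of $W$, and define $g$ as
above. Let $\eta$ be a K\"ahler form on $Y$ with integral class, and let
\[
T=\iota_*(g^*\kappa\w\eta^{n-3}),\qquad
\kappa=a_{11}+a_{22}+\tfrac i2(a_{12}-a_{21}).
\]
Since $\kappa$ is a K\"ahler form, $T$ is closed and positive of bidimension
$(1,1)$. The last term of $\kappa$ is a nonzero element of $V\otimes\R$.

Up to a Tate twist, $v\mapsto\iota_*(g^*v\w\eta^{n-3})$ is a morphism of Hodge
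structures from $V$ to $H^{2n-2}(X',\Q)$. By the hard Lefschetz theorem the
target is isomorphic to $H^2(X',\Q)$, which is the sum of $H^2(X,\Q)$ and a
space of divisor classes. By the choice of $E$ the morphism is zero. Hence
\[
\{T\}=\big\{\iota_*\big(g^*(a_{11}+a_{22})\w\eta^{n-3}\big)\big\}
\]
is the class of an algebraic cycle.

Finally, $G_*T$ is the current on $W$ defined by $c\kappa$, where $c>0$ is the
integral of $\eta^{n-3}$ over a generic fiber of $g$. If $T$ were a weak limit
of effective real cycles, then by Lemma~\ref{trap} we would have
$c\kappa=\lim[W_j]$ as currents on $P$. Smooth forms on $W$ extend to $P$, so
the same would hold on $W$. This is impossible, since
$\{\kappa\}\notin N^1(W)$.
\end{proof}

\end{document}
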